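\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{case1}{Case 1}
\newtheorem*{case2}{Case 2}
\newtheorem*{case2a}{Case 2a}
\newtheorem*{case2b}{Case 2b}

\numberwithin{equation}{section}

\DeclareMathOperator{\slope}{slope}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Line}{{\mathbb P}^1}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}

\begin{document}

\title[Algebraic relations between orbits]
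{Algebraic relations between orbits of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\dots,f_r$ be complex rational functions of degree at least
two, let $x_1,\dots,x_r\in\Line(\C)$, and suppose that no pair
$(f_i,x_i)$ is conjugate to a pair defined over $\Qbar$.  We prove
that, for every subvariety $V$ of $(\Line)^r$, the tuples
$(n_1,\dots,n_r)$ with $(f_1^{n_1}(x_1),\dots,f_r^{n_r}(x_r))\in V$
form a finite union of cosets of subsemigroups of $\N^r$.  This
settles the function field case of the Mordell--Lang problem of
Ghioca, Tucker and Zieve for products of orbits.  In the absence of
power, Chebyshev and Latt\`es maps, we show that all algebraic
relations among the orbits come from relations between two of them.
\end{abstract}

\maketitle


\section{Introduction}

Ritt's theorems on functional decomposition \cite{Ritt} were more than
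eighty years old when Ghioca, Tucker and Zieve \cite{GTZ,GTZ2} used
them to show that two nonlinear complex polynomials have a common
iterate whenever an orbit of one meets an orbit of the other in an
infinite set.  Kuperberg and Zieve \cite{KZ}, in carrying one of
Ritt's theorems beyond polynomials, proposed doing the same for this
result, and Pakovich \cite{P} has recently proved it for all rational
functions.  Equality, however, is only the simplest relation that can
hold between points of different orbits.  The question behind this
line of work \cite[\S 1]{GTZ2} is whether products of orbits behave
like the finitely generated groups in the Mordell--Lang conjecture.
We write $f^n$ for the $n$-th iterate of $f$, and
$\N=\{0,1,2,\dots\}$.

\begin{definition}\label{ML}
Let $f_1,\dots,f_r\in\C(z)$ have degree at least $2$, and let
$x_1,\dots,x_r\in\Line(\C)$.  For $n\in\N^r$ put
\[
u(n)=\bigl(f_1^{n_1}(x_1),\dots,f_r^{n_r}(x_r)\bigr).
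\]
The pairs $(f_i,x_i)$ have the \emph{Mordell--Lang property} if, for
every subvariety $V$ of $(\Line)^r$, the set
$\Sigma_V=\{n\in\N^r: u(n)\in V\}$ is \emph{semilinear}, that is, a
finite union of sets $a+\N m_1+\dots+\N m_k$ with
$a,m_1,\dots,m_k\in\N^r$.
\end{definition}

This notation is in force throughout the paper.  A rational function
is \emph{special} if it is a Latt\`es map or is conjugate to
$z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial.
When all the $f_i$ are special, the Mordell--Lang property follows
from the classical Mordell--Lang theorem (cf.\ Lemma~\ref{special}).
For other maps, the known results restrict the variety, the exponents,
or the orbits.  The paper \cite{GTZ2} treats lines when the $f_i$ are
polynomials, and \cite{P} treats the diagonal in $(\Line)^2$; see
\cite{DG} for an earlier result on the diagonal over function fields.
If one imposes $n_1=\dots=n_r$, the problem becomes the usual dynamical
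Mordell--Lang conjecture \cite{BGT}, which for products of curves has
been proved by Mishra (see \cite[Theorem~1]{Sur}).  Scanlon \cite{Sc}
described the analytic relations on a single orbit converging to a
non-archimedean attracting point.  For general commuting endomorphisms
the analogous property fails badly \cite{SY}.

Call a pair $(f,x)$ \emph{algebraic} if it is conjugate under
$\PGL_2(\C)$ to a pair defined over $\Qbar$, and \emph{transcendental}
otherwise.  Our main result allows any number of orbits, any
subvariety, and independent exponents:

\begin{thm}\label{mainthm}
Suppose that, for each $i$, either $(f_i,x_i)$ is transcendental or
$f_i$ is special.  Then the pairs $(f_i,x_i)$ have the Mordell--Lang
property.
\end{thm}

No independence between the pairs is assumed.  For instance, the
$f_i$ may be arbitrary functions in $\Qbar(z)$ and the $x_i$ arbitrary
transcendental numbers in $\Qbar(\pi)$; or we may take $f_i=z^2+\pi^i$
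with arbitrary $x_i$.  Thus Theorem~\ref{mainthm} is the counterpart,
for products of orbits, of the Mordell--Lang theorem over function
fields of characteristic zero \cite{Bu}.  We do not settle the case of
several algebraic pairs.

By an elementary reduction, Theorem~\ref{mainthm} follows from the
next result, which says that a non-special transcendental orbit never
takes part in a relation that needs three or more orbits.

\begin{thm}\label{key}
Let $r\ge 2$, and let $V$ be an irreducible hypersurface in
$(\Line)^r$ whose equation involves every coordinate.  Suppose that
$f_1$ is not special, that $(f_1,x_1)$ is transcendental, and that $V$
contains a Zariski dense set of points $u(n)$.  Then $r=2$, and $V$ is
invariant under $(f_1^a,f_2^b)$ for some $a,b\ge 1$.
\end{thm}

Note that there is no hypothesis on the other pairs.  When $V$ is the
diagonal, the conclusion is that $f_1^a=f_2^b$.  For non-special maps
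we obtain a description of all relations:

\begin{cor}\label{structure}
Suppose that no $f_i$ is special, and that at most one of the pairs
$(f_i,x_i)$ is algebraic.  Up to the order of the coordinates, every
irreducible subvariety of $(\Line)^r$ containing a dense set of points
$u(n)$ is a product of points and curves.  Each of these curves is
invariant under a map $(f_i^{a_i})_i$ with all $a_i\ge 1$, where $i$
runs over the coordinates of that curve.
\end{cor}

\begin{cor}\label{indep}
Suppose in addition that the orbits are infinite, and that the degrees
of the $f_i$ are pairwise multiplicatively independent.  If $V$ is a
proper subvariety of $(\Line)^r$, then $u(n)\notin V$ whenever
$\min_i n_i$ is sufficiently large.
\end{cor}

The proof of Theorem~\ref{key} begins with the familiar $p$-adic
parametrization of orbits \cite{BGT}.  With several exponents this is
not enough, since an analytic function of several variables can have
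infinitely many integer zeros for no apparent reason.  Our remedy is
to produce an identity in two continuous variables.  One of them
interpolates the solutions $n$.  The other moves the starting points
if the maps have constant coefficients; otherwise it comes from a
prime modulo which one orbit falls into a critical cycle.
Differential elimination then shows that the linearizing functions of
some of the $f_i$ are dependent over the differentially algebraic
functions.  We conclude using a different theorem of Ritt
\cite{Ritt2}, on the hypertranscendence of these functions, and the
work of Medvedev and Scanlon on invariant varieties.  Faltings'
theorem is not used in this proof.

In Section~\ref{secred} we reduce our results to a statement about
sequences.  Section~\ref{secdiff} contains the functional
transcendence we need, Section~\ref{secchart} the $p$-adic analysis,
and Section~\ref{secprime} the choice of the prime.  We combine these
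in Section~\ref{proofsec}, and end with some examples and questions.


\section{Reduction to hypersurfaces}
\label{secred}

A sequence of points of an irreducible variety is \emph{generic} if
each proper subvariety contains only finitely many of its terms.  Every
sequence in a variety has a subsequence which is generic in some
irreducible subvariety.  We will need the same fact for other
Noetherian rings.

\begin{lemma}\label{generic}
Let $e_1,e_2,\dots$ be homomorphisms from a Noetherian ring $\cO$ to a
field.  After passing to a subsequence, there is a prime ideal $\fp$
such that every $e_\nu$ kills $\fp$, while each element outside $\fp$
is killed by only finitely many $e_\nu$.
\end{lemma}

\begin{proof}
Choose the subsequence so that $\fp=\bigcap_\nu\ker e_\nu$ is maximal
among the ideals of this form.
\end{proof}

When a sequence $n^{(\nu)}\in\N^r$ is under discussion, we put
$u^{(\nu)}=u(n^{(\nu)})$, and for $\nu<\nu'$ we write
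$\Delta n=n^{(\nu')}-n^{(\nu)}$.  We will prove the following form of
Theorem~\ref{key}.

\begin{prop}\label{seq}
In the situation of Theorem~\ref{key}, let $u^{(\nu)}$ be generic in
$V$.  Then $r=2$ and, after passing to a subsequence along which $n_1$
and $n_2$ strictly increase, $V$ is invariant under
$(f_1^{\Delta n_1},f_2^{\Delta n_2})$ for all $\nu<\nu'$.
\end{prop}

Computing the degree of the induced endomorphism of $V$ by means of
the two projections, we see that in this situation
\begin{equation}\label{degrees}
(\deg f_1)^{\Delta n_1}=(\deg f_2)^{\Delta n_2}.
\end{equation}

We first dispose of the special maps.  Semilinear sets are the sets
definable in Presburger arithmetic \cite{GS}.  In particular they are
closed under products and finite intersections, and they include the
intersection of $\N^r$ with any coset of a subgroup of $\Z^r$.

\begin{lemma}\label{special}
If every $f_i$ is special and every orbit is infinite, then the pairs
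$(f_i,x_i)$ have the Mordell--Lang property.
\end{lemma}

\begin{proof}
For each $i$ there are a group $G_i$, which is ${\mathbb G}_m$ or an
elliptic curve, an endomorphism $\alpha_i$ of $G_i$, and a nonconstant
map $\chi_i\colon G_i\to\Line$ with
$f_i\circ\chi_i=\chi_i\circ\alpha_i$.  (Take as origin a fixed point
of the affine map inducing $f_i$.)  Write $x_i=\chi_i(\tilde x_i)$, so
that $\tilde x_i$ is not torsion.  The points
$(\alpha_i^{n_i}\tilde x_i)_i$ lie in the finitely generated group
$\Gamma=\prod\Z[\alpha_i]\tilde x_i\cong\prod\Z[\alpha_i]$.  By the
Mordell--Lang theorem for semiabelian varieties, due to Laurent,
Faltings, Vojta and McQuillan (see \cite{McQ}), the preimage of $V$
meets $\Gamma$ in a finite union of cosets of subgroups.  Membership
in one of these cosets is expressed by congruences on the
$\alpha_i^{n_i}$, and by linear equations in the numbers
$\alpha_i^{n_i}$ and their complex conjugates.  The congruences define
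a semilinear set, as $\alpha_i^n$ is eventually periodic modulo any
positive integer.  By the Mordell--Lang theorem for tori, the
equations define a finite union of cosets of subgroups of $\Z^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm} and the corollaries,
assuming Proposition~\ref{seq}]
It is enough to show that every sequence in $\Sigma_V$ has a
subsequence lying in a semilinear subset of $\Sigma_V$.  Indeed, list
the semilinear subsets of $\Sigma_V$ as $S_1,S_2,\dots$; if $\Sigma_V$
is not semilinear, then a sequence with
$n^{(\nu)}\in\Sigma_V\setminus(S_1\cup\dots\cup S_\nu)$ has no such
subsequence.

We may assume that $u^{(\nu)}$ is generic in an irreducible
$Y\subseteq V$.  Let $z_1,\dots,z_r$ be the coordinates on $Y$.
Suppose that $z_j$ is nonconstant, $f_j$ is not special, and
$(f_j,x_j)$ is transcendental.  Let $J$ be the set of $i$ such that
$z_i$ is nonconstant and algebraic over $\C(z_j)$.  The projection of
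$Y$ to a minimal algebraically dependent set of coordinates containing
$z_j$ satisfies the hypotheses of Proposition~\ref{seq}, so such a set
has two elements.  Hence $z_j$ is transcendental over
$\C(z_i:i\notin J)$.  It follows that $Y$ is the product of its
projection $Y_J$ to the coordinates in $J$, which is a curve, with its
projection to the other coordinates.

Apply Proposition~\ref{seq} to $j$ and each $i\in J\setminus\{j\}$ in
turn.  By \eqref{degrees}, the vectors $(n_i^{(\nu)})_{i\in J}$ then
lie on a line.  Fix one difference $\Delta n$, and let
$\Psi=(f_i^{\Delta n_i})_{i\in J}$.  The curves relating $z_j$ to the
other $z_i$ with $i\in J$ cut out a one-dimensional closed set which
is mapped into itself by $\Psi$ and has $Y_J$ as a component.  Thus
$Y_J$ is preperiodic.  It contains infinitely many points of a single
$\Psi$-orbit, so it is periodic, say of period $l$.  Therefore a
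subsequence of $(n_i^{(\nu)})_{i\in J}$ lies on a ray
$a+\N\, l(\Delta n_i)_{i\in J}$, all of whose elements give points of
$Y_J$.

Split off all the factors $Y_J$, and all the constant coordinates.
For a constant coordinate, the possible values of $n_i$ form a single
number or an arithmetic progression.  Under the hypothesis of
Theorem~\ref{mainthm}, the remaining factor of $Y$ involves only
special maps, and Lemma~\ref{special} applies to it.  The product of
the semilinear sets attached to the factors is the required subset of
$\Sigma_V$.

Under the hypothesis of Corollary~\ref{structure}, the remaining factor
is at most one copy of $\Line$.  This proves that corollary: an
irreducible variety with a dense set of points $u(n)$ contains a
generic sequence of them, because these points are defined over a
countable field.  Finally, if Corollary~\ref{indep} failed, we could
choose the sequence so that no $z_i$ is constant.  By \eqref{degrees}
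each $J$ would be a singleton, giving $Y=(\Line)^r$.
\end{proof}


\section{Linearizing series}
\label{secdiff}

All fields in this section have characteristic zero.  Let $f$ be a
rational function of degree at least $2$ which fixes $0$.  A
\emph{linearizing series of type $(\kappa,e)$} for $f$, where
$\kappa\ne 0$ and $e\ge 1$, is a formal power series $P$ with
$P(0)=0\ne P'(0)$ and
\[
f(P(w))=P(\kappa w^e).
\]
If $e=1$ then $\kappa=f'(0)$ and $P$ is a Poincar\'e function.  If
$e>1$ then, up to scaling $w$, it is the inverse of a B\"ottcher
coordinate.  A series is \emph{differentially algebraic} if it
satisfies a nontrivial algebraic differential equation with constant
coefficients.

\begin{thm}[Ritt \cite{Ritt2}, Becker--Bergweiler \cite{BB}]
\label{hyper}
Let $P$ be a linearizing series of type $(\kappa,e)$ for a non-special
$f\in\C(z)$.  If $e>1$ or $|\kappa|>1$, then $P$ is not differentially
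algebraic.
\end{thm}

The same holds over any field if $e>1$ or $\kappa$ is transcendental
over $\Q$.  Indeed, the coefficients of $f$ and $P$ generate a
countable field, which in the second case embeds in $\C$ in such a way
that $|\kappa|>1$.

\begin{lemma}\label{rot}
Let $P$ be a linearizing series of type $(\kappa,1)$ for a non-special
$f$, with $\kappa$ transcendental over $\Q$.  Then there are only
finitely many roots of unity $\xi$ for which $P(w)$ and $P(\xi w)$ are
algebraically dependent over the constants.
\end{lemma}

\begin{proof}
We may work over $\C$ with $|\kappa|>1$, so that $P$ converges and $0$
is in the Julia set.  Let $\mu$ be the measure of maximal entropy of
$f$.  For $\xi$ as in the statement, the curve parametrized by
$(P(w),P(\xi w))$ is invariant under $(f,f)$.  The pullbacks of $\mu$
to its normalization under the two projections are proportional, since
both are multiples of the measure of maximal entropy of the induced
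endomorphism.  So the map $P(w)\mapsto P(\xi w)$, defined on the image
of a fixed small disc about $0$, multiplies $\mu$ by a constant.  This
constant is $1$ because the map has finite order.  These maps form a
normal family with no constant limit.  By Levin's theorem \cite{Le},
for non-special $f$ any such family of local symmetries of $\mu$ is
finite.
\end{proof}

\begin{thm}[Medvedev \cite{Me}, Medvedev--Scanlon {\cite[\S 2]{MS}};
see also \cite{X}]\label{trivial}
Let $h_1,\dots,h_m$ be non-special rational functions of degree at
least $2$ over an algebraically closed field, where $m\ge 2$.  If a
proper irreducible subvariety of $(\Line)^m$ is invariant under
$(h_1,\dots,h_m)$, then its projection to some pair of coordinates is
not dominant.
\end{thm}

We need a relative version.  Its proof is the geometric form of a
standard argument with Morley sequences.

\begin{lemma}\label{pair}
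Let $C\subseteq\cD\subseteq\cM$ be fields, with $C$ algebraically
closed and $\cD$ algebraically closed in $\cM$.  Let $g$ be a
$C$-endomorphism of $\cM$ with $g(\cD)\subseteq\cD$.  Suppose that
$y_1,\dots,y_m\in\cM\setminus\cD$ satisfy $g(y_i)=h_i(y_i)$, where the
$h_i\in C(z)$ are non-special of degree at least $2$.  If the $y_i$
are algebraically dependent over $\cD$, then two of them are
algebraically dependent over $C$.
\end{lemma}

\begin{proof}
Let $Y\subseteq(\Line)^m$ be the locus of $(y_i)$ over $\cD$.  It is
geometrically irreducible of dimension less than $m$, and no
coordinate is constant on it.  The map $h=(h_1,\dots,h_m)$ sends $Y$
into the variety $Y^g$ obtained by applying $g$ to its equations.  Let
$Y_N$ be the smallest subvariety of $(\Line)^{mN}$ which is defined
over $C$ and contains $Y^N$.  It is irreducible.  It also contains
$(Y^g)^N$, and hence is invariant under $(h,\dots,h)$.  If $Y$ is
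defined over a field of transcendence degree $q$ over $C$, then
$\dim Y_N\le N(m-1)+q$.  So for $N>q$, Theorem~\ref{trivial} gives a
relation over $C$ between two coordinates of $Y^N$.  Coordinates from
different copies of $Y$ are independent, so these two belong to the
same copy.
\end{proof}

The next lemma is our elimination step.  One should think of $\cM$ as
a field of functions of two variables, and of the $y_i$ as functions
of $w$ alone.  We use the standard fact \cite{Ko} that the constants
of a differential field are linearly disjoint from any differential
subfield, over the constants of that subfield.

\begin{lemma}\label{elim}
Let $\cM$ be a field with commuting derivations $a\mapsto\partial a$
and $a\mapsto a'$, and let $\cE$ be the subfield generated by their two
kernels.  Let $w\in\cE$ satisfy $\partial w\ne 0\ne w'$, and put
\[
\rho=\partial w/w',\qquad Da=\partial a-\rho a',\qquad
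\delta a=a'/w'.
\]
Suppose that $g_1,\dots,g_N\in\cM$ satisfy
\[
\partial g_l-\rho_l g_l'\in\cE(g_1,\dots,g_N)
\quad\text{for some }\rho_l\in\cE\setminus\{\rho\}.
\]
Let $y_1,\dots,y_m\in\ker D$, and suppose that $y_1$ is algebraic over
the field $\cE(g_1,\dots,g_N,y_2,\dots,y_m)$.  Then $y_1$ is algebraic
over $\cD_0(y_2,\dots,y_m)$, for some subfield $\cD_0$ of $\ker D$
whose elements are differentially algebraic over $\Q$ with respect to
$\delta$.
\end{lemma}

\begin{proof}
Choose a finite subset $S$ of the union of the two kernels such that
$\Q(S)$ contains $w$, $\rho$, the $\rho_l$, and the finitely many
other elements of $\cE$ involved in the hypotheses.  Let $\cF$ be the
smallest $D$-stable field containing $S$ and the $g_l$, and let
$\cD_0=\cF\cap\ker D$.  Since $\cF$ and $\ker D$ are linearly disjoint
over $\cD_0$, the element $y_1$ is algebraic over
$\cD_0(y_2,\dots,y_m)$.

We claim that $\cF'\subseteq\cF$.  The elements $a\in\cF$ with
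$a'\in\cF$ form a subfield.  This subfield contains $S$, since
$a'=-Da/\rho$ when $\partial a=0$.  It contains the $g_l$, since
\[
(\rho_l-\rho)g_l'=Dg_l-(\partial g_l-\rho_lg_l').
\]
It is stable under $D$, since $(Da)'=D(a')-\rho'a'$.  This proves the
claim.  The last identity also shows that $D(a')=\rho'a'$ for all
$a\in\ker D$, including $a=w$.  So $\delta$ preserves $\ker D$, and
therefore preserves $\cD_0$.

It remains to see that $\cD_0$ has finite transcendence degree.  Among
the generators of the $D$-field $\cF$, choose a maximal differentially
independent set, and let $\cF_0$ be the $D$-field it generates.  Then
$\cF$ has finite transcendence degree over $\cF_0$.  The field of
constants of $\cF_0$ is $\Q$, so $\cD_0$ and $\cF_0$ are linearly
disjoint over $\Q$, and the result follows.
\end{proof}


\section{$p$-adic charts}
\label{secchart}

In this section and the next, $k\subset\C$ is the algebraic closure of
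a finitely generated field, and $K=k(B)$ is the function field of a
smooth curve.  We are given finitely many rational functions, points
and polynomials defined over $K$.  We freely replace $K$ by a finite
extension, and we shrink $B$ so that these objects are regular on $B$
and the rational functions keep their degrees at every point of $B$.

Pick $\zeta\in B(k)$ and a uniformizer $t\in K$ at $\zeta$.  By
Eisenstein's theorem, the given objects are defined over $R[[t]]$ for
a finitely generated ring $R\subset k$, over which $k$ is algebraic.
We enlarge $R$ so that the resultants of the rational functions are
units in $R[[t]]$, and so that $R$ is smooth over $\Z$.  Let $\fm$ be
any maximal ideal of $R$, and let $W$ be the ring of Witt vectors of
the finite field $R/\fm$, of characteristic $p$.  There is an injection
$R\to W$ sending $\fm$ into $pW$: take \'etale coordinates vanishing at
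$\fm$, and send them to algebraically independent elements of $pW$.
Our objects are now defined over $W[[t]]$, with good reduction.  We
call this a \emph{chart} at $\zeta$.

Let $L$ be a finite extension of $W[1/p]$, and let $\varpi\in L$ with
$0<|\varpi|<1$; by varying $L$ we can give $|\varpi|$ any value in
$p^{\Q}\cap(0,1)$.  Put $T=t/\varpi$, and let
\[
A=L\langle T,T^{-1}\rangle\supset W[[t]]
\]
be the ring of analytic functions on the circle $|t|=|\varpi|$, with
its multiplicative Gauss norm $\|\cdot\|$.  Angle brackets denote
series whose coefficients tend to zero.  Rings of such series are
Noetherian, and their ideals are closed \cite{BGR}.  Every unit
$\kappa$ of $A$ has the form $\gamma T^s(1+h)$ with $\gamma\in L^*$
and $\|h\|<1$, and we write $s=\slope(\kappa)$.  An element of $W[[t]]$
without zeros on the circle is a unit of $A$, whose slope is its
number of zeros in $|t|<|\varpi|$.

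Now let $(f,x)$ be a pair over $W[[t]]$ with good reduction and
infinite orbit.  Modulo $(p,t)$, the orbit ends in a cycle.  We say
that $x$ is \emph{attracted} if this cycle has multiplier zero.  In
that case Hensel's lemma lifts it to a unique cycle over $W[[t]]$, with
multiplier $\lambda\in(p,t)$; for each value of $t$ with $|t|<1$, this
is the only cycle in its residue classes.  We say that $x$ is
\emph{strongly attracted} if moreover either
\begin{itemize}
\item $\lambda\ne 0$, and $\lambda$ has a zero in $|t|<1$; or
\item $\lambda=0$, and at $t=0$ the orbit of $x$ meets the lifted
 cycle.
\end{itemize}

Given an increasing sequence of exponents $n$, a \emph{normalization}
consists of passing to a subsequence on which $n\equiv b\pmod N$ and
$n\ge b$, replacing $(f,x,n)$ by $(f^N,f^b(x),(n-b)/N)$, and changing
the coordinate on $\Line$.  The following lemma is a version with a
parameter of the usual local normal forms (cf.\ \cite{BGT}).

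\begin{lemma}\label{normal}
Every open interval in $(0,1)$ has an open subinterval such that, when
$|\varpi|$ lies in it, the following hold after a normalization.
\begin{enumerate}
\item If $x$ is not attracted, then $f^n(z)=\Phi(n,z)$ for all
$n\in\N$, where $\Phi\in A\langle n,z/\varpi_1\rangle$ for some
$\varpi_1\in L^*$ with $\|x\|\le|\varpi_1|$.
\item If $x$ is attracted, then
\[
f^n(x)=P(\kappa^m),\qquad m=1+e+\dots+e^{n-1},
\]
where $P\in A\langle w\rangle$ is a linearizing series of type
$(\kappa,e)$, and $\kappa$ is a unit of $A$ with $\|\kappa\|<1$ and
$\slope(\kappa)\ge 0$.  The slope is positive if $x$ is strongly
attracted and $|\varpi|$ is close enough to $1$.
\end{enumerate}
If $f$ does not depend on $t$, then neither do $\Phi$ and the change
of coordinate, and $P(w)=\psi(aw)$ with $\psi\in L[[w]]$ and $a\in A$.
\end{lemma}

\begin{proof}
We may assume that $x$ and $f(x)$ lie in $(p,t)$, so that
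$f\in W[[t,z]]$.  If $x$ is not attracted, then $f$ induces an
automorphism of the finite ring $W[[t,z]]/(p,t,z)^l$ for each $l$.  So
we may assume that $f(z)-z\in(p,t,z)^l$ with $l$ large.  Let
$|\varpi_1|=\max(|p|,|\varpi|)$.  In the coordinates $t/\varpi_1$ and
$z/\varpi_1$, the map $(t,z)\mapsto(t,f(z))$ is then congruent to the
identity modulo $p^2$.  By Poonen's theorem \cite{Po}, the iterates of
such a map are given by a convergent series in $n$ and these
coordinates.  This proves (1).

If $x$ is attracted, translate the lifted fixed point to $0$, and write
$f(z)=\beta z^e(1+H(z))$ with $0\ne\beta\in W[[t]]$ and $H(0)=0$.
Restrict $|\varpi|$ to a compact interval containing the absolute value
of no zero of $\beta$.  The coefficients of $H$ then have norm at most
$\|\beta\|^{-1}$.  The product
\[
\phi(z)=z\prod_{n\ge 0}\bigl(1+H(f^n(z))\bigr)^{1/e^{n+1}}
\]
converges on a small disc, independent of $\varpi$, because $f^n(z)$
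tends to $0$ there exponentially fast, and doubly exponentially fast
if $e>1$.  We have $\phi\circ f=\beta\phi^e$.  After shrinking the
disc we have $\|\phi(z)/z-1\|<1$, so $\phi$ has an inverse $\psi$ on
it.  Replace $x$ by an iterate lying in this disc, and shrink the
interval so that $x$ has no zeros on the circle.  Put $a=\phi(x)$,
$P(w)=\psi(aw)$ and $\kappa=\beta a^{e-1}$.  Then $P(1)=x$ and
$f(P(w))=P(\kappa w^e)$, which gives the formula for $f^n(x)$.
Finally, $\kappa$ has the same slope as $\beta x^{e-1}\in W[[t]]$.  If
$x$ is strongly attracted, this element has a zero in $|t|<1$ which
does not depend on the normalization.
\end{proof}

Positive slopes are useful because they force a relation to break into
homogeneous pieces.  In the next lemma $\theta$ and $w$ are tuples of
variables, and $yT^\sigma$ stands for $(y_iT^{\sigma_i})_i$.

\begin{lemma}\label{sep}
Let $G\in A\langle\theta,w\rangle$, and suppose that
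\[
G\bigl(\theta^{(\nu)},y^{(\nu)}T^{\sigma^{(\nu)}}\bigr)=0
\qquad(\nu=1,2,\dots),
\]
where $\theta^{(\nu)}$ and $y^{(\nu)}$ have entries in the unit disc of
$L$, and each sequence $\sigma_i^{(\nu)}\in\N$ is either zero or
strictly increasing.  Then there are $b_i\in\N$, positive exactly when
$\sigma_i^{(\nu)}$ is increasing, such that along a subsequence
\[
G\bigl(\theta^{(\nu)},
(\tau^{b_i}y_i^{(\nu)}T^{\sigma_i^{(\nu)}})_i\bigr)=0
\quad\text{in }A\langle\tau\rangle.
\]
\end{lemma}

\begin{proof}
By a diagonal argument we may assume that, for each integer vector
$\gamma$, the sequence $\gamma\cdot\sigma^{(\nu)}$ is eventually
constant or tends to $\pm\infty$.  The vectors of the first kind form a
finitely generated group.  So, after discarding finitely many terms,
their sequences are constant.  Put $b=\sigma^{(2)}-\sigma^{(1)}$.

Attach to each monomial $T^lw^\alpha$ the sequence of integers
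$c(\nu)=l+\alpha\cdot\sigma^{(\nu)}$.  Two such sequences are either
equal or differ for all large $\nu$.  Write $G=\sum_cG_c$, where $G_c$
collects the terms with sequence $c$.  The ideal $J$ generated by the
$G_c$ is closed, and is generated by finitely many of them.  By the
open mapping theorem, an element of $J$ of small enough norm is a
combination of these generators with coefficients of norm less than
$1$.  Applying this to a tail of the sum, we find a finite set $S$ with
\[
J=(G_c:c\in S),\qquad G=\sum_{c\in S}(1+H_c)G_c,\qquad\|H_c\|<1.
\]

The $\nu$-th substitution sends $G_c$ to $a_cT^{c(\nu)}$ for some
$a_c\in L$, and does not increase norms.  For large $\nu$ the exponents
$c(\nu)$ with $c\in S$ are distinct.  So $\sum_{c\in S}a_cT^{c(\nu)}$
has norm $\max_{c\in S}|a_c|$, and if this is nonzero then the terms
involving the $H_c$ have smaller norm.  Since $G$ is sent to zero, we
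conclude that $J$ is sent to zero, and with it every $G_c$.  Finally,
replacing each $w_i$ by $\tau^{b_i}w_i$ multiplies $G_c$ by
$\tau^{c(2)-c(1)}$.
\end{proof}


\section{Charts with a strongly attracted orbit}
\label{secprime}

In this section we show that a map which really varies on $B$ always
has a chart in which Lemma~\ref{sep} gives information.

\begin{prop}\label{prime}
Suppose that $f\in K(z)$ is not special, and is not conjugate over
$\overline K$ to a function in $k(z)$.  If $x\in\Line(K)$ has infinite
orbit, then $x$ is strongly attracted in some chart.
\end{prop}

We use two forms of the finiteness of the unit equation $u+v=1$.  It
has finitely many solutions in units of a finitely generated domain of
characteristic zero \cite{La}, and finitely many solutions in
nonconstant units on an affine curve over $k$ \cite{Ma}.  Taking
cross-ratios, the first form shows the following.
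\begin{equation}\tag{$*$}
\parbox{0.85\textwidth}{Given an infinite orbit over $k$ and three
distinct points of $\Line(k)$, for every sufficiently large finitely
generated ring $R\subset k$ the orbit meets one of the three points
modulo some maximal ideal of $R$.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prime}]
We may assume that the critical points of $f$ lie in $\Line(K)$.  By
McMullen's theorem \cite{Mc}, an algebraic family in which all critical
points are persistently preperiodic is isotrivial or consists of
Latt\`es maps.  So some critical point $c$ has infinite orbit.  Let
$\Pi\subset\Line(K)$ be the finite union of the cycles of multiplier
zero.

We first find $\zeta_0\in B(k)$ at which $c$ becomes periodic, of exact
period $N>\max(2,\#\Pi)$.  Remove from $B$ the finitely many points at
which $c$ has a smaller period.  Choose the coordinate so that
$0,1,\infty$ are iterated preimages of $c$, and shrink $B$ accordingly.
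If there is no such $\zeta_0$, then $f^n(c)$ and $1-f^n(c)$ are units
on $B$ for all $n$.  So $f^n(c)\in k$ for large $n$.  Then $f$ maps
infinitely many elements of $k$ into $k$, whence $f\in k(z)$, contrary
to hypothesis.  There are now three possibilities for $x(\zeta_0)$.

Suppose that $x(\zeta_0)$ lands on a cycle of multiplier zero.  Then
$x$ is strongly attracted in every chart at $\zeta_0$.

Suppose that $x(\zeta_0)$ has infinite orbit.  By $(*)$, there is a
chart at $\zeta_0$ in which this orbit meets the cycle of $c(\zeta_0)$
modulo $p$.  Then $x$ is attracted, and the lifted cycle specializes at
$t=0$ to the cycle of $c(\zeta_0)$.  So $\lambda(0)=0$, while
$\lambda\ne 0$ because $N>\#\Pi$.

Suppose finally that $x(\zeta_0)$ lands on a cycle of multiplier
$\lambda_0\ne 0$.  We claim that there is a point $\zeta\in B(k)$ at
which the orbits of $x$ and $c$ are infinite and meet.  If $\lambda_0$
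is not a root of unity, embed $k$ in $\C$ or in some $\C_\ell$ so that
$|\lambda_0|>1$.  Otherwise embed $k$ in $\C$.  We work on a small disc
about $\zeta_0$ over this complete field, with coordinate $t$.

The map $f^N$ has an analytic fixed point equal to $c(\zeta_0)$ at
$t=0$.  Putting it at $z=0$, we have $f^N(z)=z^e(\beta(t)+O(z))$ with
$\beta\ne 0$, and $\beta(0)=0$ if $e=1$.  The functions
$c_n=f^{Nn}(c)$ are nonzero, and their orders of vanishing at $t=0$
strictly increase.  Fix $n$ such that $c_n/\beta$ vanishes at $0$.  For
a small $\epsilon>0$ and all small $t\ne 0$, the set
$0<|z|<\epsilon|\beta(t)|$ contains $c_n(t)$, and $f^N$ maps this set
into itself, strictly decreasing $|z|$.  So, after shrinking the disc,
$c(t)$ has infinite orbit for every $t\ne 0$.

Now choose the coordinate in which $c,f(c),f^2(c)$ are $0,1,\infty$.
Suppose that all the functions $f^n(x)$ omit these values on our disc.
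They take finitely many values at $t=0$, so they are uniformly bounded
on a smaller disc.  Over $\C$ this is Schottky's theorem, and over
$\C_\ell$ it holds because an analytic function without zeros has
constant absolute value.  Choose $n_0$ and $M$ so that the functions
$y_n=f^{n_0+Mn}(x)$ all take the same value at $t=0$, and so that the
multiplier $\mu$ of $f^M$ there satisfies $|\mu|>1$ or $\mu=1$.  If
$at^l$ is the leading term of $y_1-y_0$, then $\mu^nat^l$ is the
leading term of $y_{n+1}-y_n$.  So the coefficient of $t^l$ in
$y_n-y_0$ is $a(1+\mu+\dots+\mu^{n-1})$, which is unbounded.  This
contradiction shows that some $f^n(x)$ equals $c$, $f(c)$ or $f^2(c)$
at a point $\zeta$ of the disc.  That equation fails at $\zeta_0$,
since $\lambda_0\ne 0$.  Hence $\zeta\ne\zeta_0$ and $\zeta\in B(k)$,
which proves the claim.

We construct a chart at $\zeta$.  Enlarge $R$ so that $B$ extends to a
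smooth curve over $R$ with geometrically irreducible fibres, on which
$f$ has good reduction and $c$ is regular, with $\zeta$ and $\zeta_0$
as sections and with the chosen uniformizer as a parameter along
$\zeta$.  We also require that $f^N(c)\ne c$ on every fibre, and that
$c(\zeta)$ be congruent to no point of $\Pi(\zeta)$ modulo any maximal
ideal.  Applying $(*)$ to three iterated preimages of $c(\zeta)$, we
find $\fm$ modulo which $c(\zeta)$ is periodic, say of period $N'$.  In
the resulting chart $x$ is attracted to this residue cycle, and
$\lambda\ne 0$.

On the fibre over $\fm$, the points $f^{Nn}(c)$ converge
$\zeta_0$-adically to a fixed point of $f^N$.  If $c$ were periodic on
this fibre, it would equal that fixed point, which we have excluded.
So, in a coordinate for which $c\in W[[t]]$, the series $f^{N'}(c)-c$
lies in $(p,t)$ but not in $(p)$.  It therefore has a zero in $|t|<1$.
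At that zero the critical point $c$ lies on the lifted cycle, so
$\lambda$ vanishes.
\end{proof}


\section{Relations involving a transcendental orbit}
\label{proofsec}

In this section we prove Proposition~\ref{seq}.  No coordinate is
constant on $V$, so all the orbits are infinite, and we may assume that
each $n_i^{(\nu)}$ strictly increases.  The hypotheses and conclusion
are unaffected by normalizations and by extensions of the ground
field.  We write $F$ for an equation of $V$ in whichever affine
coordinates are in use, and often omit the superscript $\nu$.  Since
$F$ is irreducible and involves every variable,
\begin{equation}\label{minimal}
\parbox{0.8\textwidth}{a nonzero polynomial in fewer than $r$ of the
variables vanishes at only finitely many of the points $u^{(\nu)}$.}
\end{equation}

Conjugate so that $x_1,f_1(x_1),f_1^2(x_1)$ are $0,1,\infty$.  Then
some ratio of coefficients of $f_1$ is transcendental.  Extend it to a
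transcendence basis of a finitely generated field over which all our
data are defined, and let $k$ be the algebraic closure of the field
generated by the other basis elements.  The data are now defined over
the function field $K$ of a curve $B$ over $k$, and $(f_1,x_1)$ is not
conjugate to a pair over $k$.

\begin{case1}
Proposition~\ref{seq} holds if every non-special $f_i$ is conjugate to
a function in $k(z)$.
\end{case1}

\begin{proof}
After conjugating, each $f_i$ either lies in $k(z)$ or is a Latt\`es
map whose elliptic curve has $j$-invariant outside $k$.  In particular
$f_1\in k(z)$, and $x_1$ is a nonconstant function on $B$.  As $f_1$ has
infinitely many repelling periodic points, we may choose
$\zeta\in B(k)$ so that $x_1(\zeta)$ is one of them.  Take a chart at
$\zeta$ with $|\varpi|$ small, and expand elements of $A$ as series in
$v=T-1$.  After normalizations, the coordinates of $u^{(\nu)}$ are
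given by the following formulas, in which only the numbers
$y,n_i,y_i,m_i$ depend on $\nu$.
\begin{enumerate}
\item[(a)] The Poincar\'e series $P$ of $f_1$ at the repelling point
converges $p$-adically near $0$, since the multiplier $\kappa\in W$ is
neither zero nor a root of unity \cite{HY}.  As $|\varpi|$ is small, we
have $x_1=P(a)$ with $a\in A$ small, and $da/dv\ne 0$ at $v=0$.  Thus
$u_1=P(ya)$ with $y=\kappa^{n_1}$.
\item[(b)] If $i\ne 1$, $f_i\in k(z)$ and $x_i$ is not attracted, then
$u_i=\Phi_i(n_i,x_i)$.
\item[(c)] If $i\ne 1$, $f_i\in k(z)$ and $x_i$ is attracted, then
$u_i=\psi_i(y_ia_i\exp(m_i\ell_i))$.  Here we have written
$\kappa_i=\gamma_i\exp(\ell_i)$ with $\gamma_i\in L$ and
$\ell_i\in vL[[v]]$, and $y_i=\gamma_i^{m_i}$.
\item[(d)] If $f_i\notin k(z)$, then
$u_i=\chi(\alpha^{n_i}\tilde x)$ as in Lemma~\ref{special}, with
$\alpha\in\Z$.  We may assume that the elliptic curve has good
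reduction in our chart, and that $\tilde x$ is defined over $W[[t]]$.
Choose $N\ge 1$ so that $N\tilde x$ is the exponential of a small
element $\ell_i\in A$, and pass to a subsequence on which
$\alpha^{n_i}=b+Nm_i$ with $b$ fixed.  Then $u_i$ is a fixed rational
function over $K$ of the point $Z_i=\exp(m_i\ell_i)$ of the elliptic
curve, whose two affine coordinates near the origin lie in
$A\langle m_i\rangle$.
\end{enumerate}

Let $\theta$ be the list of the parameters $y,n_i,y_i,m_i$ that occur.
Their values $\theta^{(\nu)}$ lie in the unit disc of $L$.  Regarding
them as variables, the series in (a)--(d) have coefficients in
$\cO=L\langle\theta\rangle$.  Apply Lemma~\ref{generic} to the
evaluations at the $\theta^{(\nu)}$.  The singular locus of $\cO/\fp$
is a proper closed set, so some $\theta^{(\nu_0)}$ is a regular point.
Completing there embeds $\cO/\fp$ in $L[[s]]$, where
$s=(s_1,\dots,s_q)$.  Our formulas now define elements $U_1,\dots,U_r$
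of the fraction field $\cM$ of $L[[s,v]]$.  A polynomial over $L[[v]]$
vanishes at $(U_i)$ if and only if it vanishes at $u^{(\nu)}$ for all
large $\nu$.  So $F(U_1,\dots,U_r)=0$, and by \eqref{minimal} this is
a nontrivial equation for $U_1$.

Let $'$ denote $\partial/\partial v$, and let $\partial$ be a general
$L$-linear combination of the $\partial/\partial s_l$.  We use the
notation of Lemma~\ref{elim} with $w=ya$.  Note that $\partial w\ne 0$,
since $y$ takes infinitely many values, and that $DU_1=0$.

If $i$ is of type (b) or (c) and $x_i$ is constant, then $U_i'=0$, so
$U_i\in\cE$.  Let $I$ be the set of the other indices of these two
types.  For $i\in I$ we have $U_i'\ne 0$, and
$\rho_i:=\partial U_i/U_i'$ lies in $\cE$.  Indeed, the identity
$\Phi_i(n+n',z)=\Phi_i(n,\Phi_i(n',z))$ gives
$\partial\Phi_i/\partial n=\eta_i(z)\,\partial\Phi_i/\partial z$ for
some series $\eta_i$, so that in types (b) and (c) respectively
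\[
\rho_i=\frac{\eta_i(x_i)\,\partial n_i}{x_i'}\qquad\text{and}\qquad
\rho_i=\frac{\partial y_i/y_i+\ell_i\,\partial m_i}
{a_i'/a_i+m_i\ell_i'}.
\]
In type (d), $\partial Z_i$ is $\ell_i\,\partial m_i$ times the
invariant vector field at $Z_i$.  So the two coordinates of $Z_i$
satisfy the hypothesis on the $g_l$ in Lemma~\ref{elim}, with
$\rho_l=0$.  If $\rho_i\ne\rho$ for all $i\in I$, that lemma shows that
$U_1=P(w)$ is differentially algebraic with respect to $\delta$.  Since
$\delta^lU_1=P^{(l)}(w)$, this contradicts Theorem~\ref{hyper}.

Hence $\rho_i=\rho$ for some $i\in I$.  As $\partial$ is general, this
means that
\[
\frac{\partial U_i}{\partial s_l}\,U_1'=
\frac{\partial U_1}{\partial s_l}\,U_i'\qquad(1\le l\le q).
\]
Now $U_1'$ is a unit of $L[[s,v]]$, so $s$ and $U_1-U_1(0,0)$ are
formal coordinates.  In these coordinates, $U_i$ does not depend on
$s$.  The functions $u_1^{(\nu_0)}$ and $u_i^{(\nu_0)}$ on $B$ satisfy
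an irreducible equation $Q=0$ with constant coefficients.  Then
$Q(U_1,U_i)$ is independent of $s$ and vanishes at $s=0$, so it is
zero.  Thus $Q(u_1^{(\nu)},u_i^{(\nu)})=0$ for all large $\nu$.  By
\eqref{minimal} we get $r=2$, and $V$ is the curve $Q=0$.  Each
$u^{(\nu)}$ is nonconstant, and so is a generic point of $V$ over the
constants.  The map $(f_1^{\Delta n_1},f_2^{\Delta n_2})$ has constant
coefficients and sends $u^{(\nu)}$ to $u^{(\nu')}$, so it preserves
$V$.
\end{proof}

\begin{case2}
Proposition~\ref{seq} holds if some non-special $f_j$ is not conjugate
to a function in $k(z)$.
\end{case2}

By Proposition~\ref{prime}, there is a chart in which $x_j$ is strongly
attracted.  Apply Lemma~\ref{normal} to all the pairs, with $|\varpi|$
close to $1$.  Let $I$ be the set of $i$ such that $x_i$ is attracted
and $\slope(\kappa_i)>0$; then $j\in I$.  For each attracted $x_i$,
write
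\[
\kappa_i^{m_i}=\gamma_i^{m_i}\,T^{m_i\slope(\kappa_i)}\,(1+h_i)^{m_i},
\qquad |\gamma_i|<1,\quad\|h_i\|<1.
\]
Fix a large $l$, and pass to a subsequence on which
$m_i=m_i^0+p^l\theta_i$ with $m_i^0$ constant and $\theta_i\in\N$.
Then $(1+h_i)^{m_i}\in A\langle\theta_i\rangle$.  For the points which
are not attracted, put $\theta_i=n_i$.  The equations $F(u^{(\nu)})=0$
now have the form considered in Lemma~\ref{sep}.  So there are
positive integers $b_i$ such that, along a subsequence,
\begin{equation}\label{tau}
F\Bigl(\bigl(P_i(\kappa_i^{m_i}\tau^{b_i})\bigr)_{i\in I},\,
(u_i)_{i\notin I}\Bigr)=0\quad\text{in }A\langle\tau\rangle.
\end{equation}

Let $\Omega$ be an algebraic closure of the fraction field of $A$.  We
may assume that the sequence
$((\kappa_i^{m_i})_{i\in I},(u_i)_{i\notin I})$ is generic in an
irreducible variety over $\Omega$.  Let $M$ be an algebraic closure of
its function field, and $((w_i)_{i\in I},(v_i)_{i\notin I})$ its
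generic point.  For $i\in I$ put
$y_i=P_i(w_i\tau^{b_i})\in M[[\tau]]$.  Comparing coefficients of
powers of $\tau$ in \eqref{tau}, we get $F((y_i),(v_i))=0$.  This is a
nontrivial equation for $y_j$.  For if the leading coefficient of $F$
in the $j$-th variable vanished at $((y_i),(v_i))$, then we could
specialize to each $\nu$ and put $\tau=1$, contradicting
\eqref{minimal}.

Choose $\omega\in M$ with $\omega^{b_j}=w_j$, and put
\[
z=\omega\tau,\qquad c_i=w_i/\omega^{b_i},\qquad
J=\{i\in I:c_i\in\Omega\}.
\]
Thus $y_i=P_i(c_iz^{b_i})$ and $j\in J$.  As $\omega\notin\Omega$,
there is a derivation $\partial$ of $M$ over $\Omega$ which kills
neither $\omega$ nor any $c_i$ with $i\in I\setminus J$.  Let
$C\subset M$ be its kernel, which is algebraically closed.  Extend
$\partial$ coefficientwise to $\cM=M((\tau))$, let $'$ be $d/d\tau$, and
use the notation of Lemma~\ref{elim} with $w=z$.  Then
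$\ker D=C((z))$, on which $\delta=d/dz$, and
\[
\frac{\partial y_i}{y_i'}=\rho+\frac{\tau\,\partial c_i}{b_ic_i}
\qquad(i\in I).
\]
Let $\cD$ be the field of differentially algebraic series in $C((z))$.
It is algebraically closed in $C((z))$, and is stable under the
substitutions $z\mapsto qz^E$ with $q\in C^*$ and $E\ge 1$.  By
Lemma~\ref{elim}, with the $y_i$ for $i\in I\setminus J$ as the $g_l$,
the series $y_j$ is algebraic over $\cD(y_i:i\in J\setminus\{j\})$.

If $i\in J$ and $e_i=1$, then the multiplier $\kappa_i$ has positive
slope, so it is transcendental over $\Q$.  Since the multipliers of a
special map are algebraic, a special $f_i$ with $i\in J$ must have
$e_i>1$.  It is then a power or Chebyshev map, so $P_i$ is algebraic
and $y_i\in\cD$.  For non-special $f_i$ we have $y_i\notin\cD$, by
Theorem~\ref{hyper}.  Let $J_1$ and $J_2$ be the sets of $i\in J$ such
that $f_i$ is not special and $e_i=1$ or $e_i>1$, respectively.  We
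have shown that
\begin{equation}\label{dep}
\text{the $y_i$ with $i\in J_1\cup J_2$ are algebraically dependent
over $\cD$.}
\end{equation}

We next find substitutions which act on these series as the dynamics
does.  The generic point $(w_i)_{i\in J}$ lies on the closed curve
parametrized by $(c_iz^{b_i})_{i\in J}$, which is defined over
$\Omega$.  So there are $\omega_\nu\in\Omega^*$ with
\begin{equation}\label{omega}
\kappa_i^{m_i^{(\nu)}}=c_i\,\omega_\nu^{b_i}\qquad(i\in J).
\end{equation}
For $\nu<\nu'$, the functional equation of $P_i$ then gives
\begin{equation}\label{subst}
y_i\bigl(\omega_{\nu'}(z/\omega_\nu)^{E_i}\bigr)
=f_i^{\Delta n_i}(y_i(z)),\qquad\text{where }E_i=e_i^{\Delta n_i}.
\end{equation}
Here $E_i=1$ for $i\in J_1$.  We claim that $E_i$ is also independent
of $i\in J_2$.  Extend the norm to $\Omega$, and take logarithms of
norms in \eqref{omega}.  For $i,i'\in J_2$, we find a positive rational
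number $\alpha$ such that $e_i^{n_i}-\alpha e_{i'}^{n_{i'}}$ is
independent of $\nu$.  By the finiteness of the unit equation this
constant is zero, which proves the claim.  Case~2 now follows from
\eqref{dep} and the next two assertions.

\begin{case2a}
If $(y_i)_{i\in J_1}$ or $(y_i)_{i\in J_2}$ is algebraically dependent
over $\cD$, then Proposition~\ref{seq} holds.
\end{case2a}

\begin{proof}
By \eqref{subst} and Lemma~\ref{pair}, there are distinct indices
$i,i'$, both in $J_1$ or both in $J_2$, such that $Q(y_i,y_{i'})=0$ for
an irreducible polynomial $Q$ over $C$.  Since both series lie in
$\Omega[[z]]$, we may take $Q$ over $\Omega$.  Substitute
$z=\omega_\nu\tau$.  By \eqref{omega} the two series become elements of
$A\langle\tau\rangle$, whose values at $\tau=1$ are $u_i^{(\nu)}$ and
$u_{i'}^{(\nu)}$.  Thus $Q(u_i^{(\nu)},u_{i'}^{(\nu)})=0$ for all
$\nu$.  By \eqref{minimal} we get $r=2$, and $V$ is the locus of
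$(y_1,y_2)$ over $\Omega$.  Now \eqref{subst} shows that $V$ is
invariant under $(f_1^{\Delta n_1},f_2^{\Delta n_2})$ for all
$\nu<\nu'$.
\end{proof}

\begin{case2b}
If $(y_i)_{i\in J_1}$ and $(y_i)_{i\in J_2}$ are each algebraically
independent over $\cD$, then so is their union.
\end{case2b}

\begin{proof}
Suppose not.  Then $J_1$ and $J_2$ are nonempty, and $(y_i)_{i\in J_1}$
is algebraically dependent over the algebraic closure $\cD_2$ of
$\cD(y_i:i\in J_2)$ in $C((z))$.  Fix $\nu<\nu'$, and let $E>1$ be the
common value of $E_i$ on $J_2$.  If $\xi^{E^l}=1$, then iterating
\eqref{subst} shows that $y_i(\xi z)$ and $y_i(z)$ have the same image
under $f_i^{l\Delta n_i}$, for each $i\in J_2$.  So $z\mapsto\xi z$
preserves $\cD_2$, and $(y_i(\xi z))_{i\in J_1}$ is again algebraically
dependent over $\cD_2$.

For $i,i'\in J_1$, the roots of unity $\xi$ such that $y_i(\xi z)$ and
$y_{i'}(z)$ are algebraically dependent over $C$ form either the empty
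set or a coset of the corresponding group for $i'=i$.  That group is
finite by Lemma~\ref{rot}.  Hence we can choose roots of unity
$\xi_1,\dots,\xi_N$ of order dividing a power of $E$, with $N>\#J_2$,
such that no two of the series
\[
y_i(\xi_lz)\qquad(i\in J_1,\ 1\le l\le N)
\]
are algebraically dependent over $C$.  The substitution
$z\mapsto\omega_{\nu'}z/\omega_\nu$ acts on each of them as an iterate
of the corresponding $f_i$.  So by Lemma~\ref{pair} they are
algebraically independent over $\cD$.  But their transcendence degree
over $\cD$ is at most $\#J_2+N(\#J_1-1)$, which is less than $N\#J_1$.
\end{proof}

This completes the proof of Proposition~\ref{seq}, and with it the
proofs of all the results stated in the introduction.


\section{Examples and questions}

Theorem~\ref{mainthm} fails if we admit maps of degree one.  For
transcendental $\lambda$, take $(f_1,x_1)=(\lambda z,1)$ and
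$(f_2,x_2)=(z^2,\lambda)$.  If $V$ is the diagonal, then
$\Sigma_V=\{(2^m,m):m\in\N\}$, which is not semilinear.

Special maps must be excluded from Theorem~\ref{key} and
Corollary~\ref{structure}.  If $f_1=f_2=f_3=z^2$ and the starting
points are $\lambda$, $\lambda+1$ and $\lambda(\lambda+1)$, then the
points $u(n,n,n)$ are dense in the surface $z_1z_2=z_3$.

The main remaining question is whether algebraic pairs have the
Mordell--Lang property.  For non-special maps nothing else remains.
Indeed, the argument of Section~\ref{secred} splits off all the
transcendental pairs, so a positive answer over $\Qbar$ would imply a
positive answer over $\C$.  Our method does not reach that case, since
both of our constructions of a second variable use the curve $B$.  A
natural test is the equation $f^l(x)+g^m(y)=h^n(w)$ over a number
field, with $n$ large but much smaller than $l$ and $m$.  Pulling back
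by iterates of $f$ and $g$ produces rational points on curves which
now vary with $n$, so Faltings' theorem does not apply directly.  We
do not know how to handle this equation for general rational
functions.


\end{document}
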